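# The condensate fraction in optical lattices beyond the two-loop approximation

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the ground state of the Bose–Hubbard model on the infinite cubic lattice in $d\ge2$ dimensions. We prove that the condensate fraction and the energy have complete asymptotic expansions in $1/(\nu+\frac12)$ at fixed $U(\nu+\frac12)/J$, where $\nu$ is the filling factor. The two-loop coefficients are given as convergent integrals. We also obtain a bound that needs no small parameter: in three dimensions, at every integer filling, more than a quarter of the atoms are condensed for all $U/J\le4(\nu+1)$. The zero of the condensate fraction found earlier in a two-loop calculation, at $U/J\approx6$–$6.5$, is therefore not a phase transition of the model.

## I. INTRODUCTION

Bosonic atoms in a deep optical lattice are described by the Bose–Hubbard Hamiltonian

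$$
H_{\rm BH}=J\sum_{\langle xy\rangle}(a_x-a_y)^\dagger(a_x-a_y)+\frac U2\sum_x a_x^{\dagger2}a_x^2,\qquad J,U>0, \tag{1}
$$

where each bond is counted once. At integer filling $\nu$, increasing $\kappa=U/J$ turns the superfluid into a Mott insulator [1].

Kleinert, Narzikulov and Rakhimov [2] calculated the condensate fraction $n_0$ and the ground state energy to two loops. In three dimensions they found that $n_0$ vanishes at $\kappa\approx6$–$6.5$ for $\nu=1,2,3$, and they interpreted this as the Mott transition. Two questions arise:

1) Does a loop expansion describe the infinite lattice with a controlled error, although the phonons have no gap?

2) How large can the coupling be made, at a given filling, with a guarantee that the condensate survives?

Earlier work falls into two classes. The first is approximate or numerical. It includes the Bogoliubov approximation [3], the two-loop energy of the continuum gas [4], and expansions in density and phase [5]. Monte Carlo simulation gives $\kappa_{\rm crit}=29.34$ for $d=3$, $\nu=1$ [6], and strong-coupling series give a critical value growing linearly with $\nu$ [7].

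The second class is rigorous, but concerns other regimes.

- Reflection positivity proves condensation for hard-core bosons at half filling [8,9]. The insulating side is accessible to convergent expansions [10].
- For (1), the leading energy is known at low density and at large coordination number [11]. The transition has been proved for the Gutzwiller functional [12].
- For the dilute continuum gas in three dimensions, recent preprints establish condensation and the leading, Bogoliubov term of the depletion [13].
- Expansions to all orders are known for confined mean-field gases, where there is a gap [14].

We set $J=1$ and prove the following. The quantities $n_0$ and $e$, the energy per site, are defined in Sec. II.

**Theorem 1.** *Let $d\ge2$ and $g>0$. Put $\rho=\nu+\frac12$ and $U=g/\rho$. There are numbers $A_j,e_j$, depending only on $d$ and $g$, such that for every $N$, as $\nu\to\infty$,*

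$$
\nu n_0=\rho-\sum_{j=1}^N\frac{A_j}{\rho^{j-1}}+O(\rho^{-N}),\qquad
e=\frac U2\nu(\nu-1)+\sum_{j=1}^N\frac{e_j}{\rho^{j-1}}+O(\rho^{-N}). \tag{2}
$$

*The one- and two-loop coefficients are given by Eqs. (27)–(29).*

**Theorem 2.** *Let $d=3$ and let $\nu\ge1$ be an integer. Then $n_0>\frac14$ for all $0<U\le4(\nu+1)$. For $\nu=1$ and $U\le6.5$ one has $n_0>0.41$.*

Several of our tools have a history. Duplicated variables come from the theory of correlation inequalities [15], and positivity on a doubled Fock space was used for a single site in Ref. [12]. The preservation of zero-free regions follows the Lee–Yang literature [16], and its use to bound moments goes back to Newman [17]. The nearest-neighbor sum rule is that of Kennedy, Lieb and Shastry [8]. Integration by parts with a small artificial mass was used for the classical plane rotator by Bricmont et al. [18]. Here these ideas are combined with an infrared bound for (1) that needs no reflection positivity.

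Sections II and III contain the infrared bound and bounds on all higher correlations. Section IV gives a criterion for condensation. In Sec. V we establish the expansion, and in Sec. VI we calculate its two-loop terms. Sections VII and VIII discuss and summarize the results. The arithmetic for Theorem 2 is in the Appendix.

## II. THE HAMILTONIAN AND AN INFRARED BOUND

Consider a periodic cube with $N_s=L^d$ sites. We write

$$
z_0=2d,\qquad c_k=\frac1d\sum_{i=1}^d\cos k_i,\qquad \varepsilon_k=z_0(1-c_k),\qquad \int=\int_{[-\pi,\pi]^d}\frac{d^dk}{(2\pi)^d}.
$$

As in Ref. [2], the condensate is defined by breaking the gauge symmetry. With $n_x=a_x^\dagger a_x$ and $\hat N=\sum_xn_x$, let

$$
H=H_{\rm BH}-\mu\hat N-h\sum_x(a_x+a_x^\dagger),\qquad h>0 .
$$

By the Perron–Frobenius theorem, $H$ has a unique ground state $\Psi$, positive in the occupation basis. Denote its energy by $E_0$. The quartic term dominates $H$ in finite volume, so all vectors to which we apply unbounded operators lie in the domain of every power of $\hat N$.

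The density increases strictly from $0$ to $\infty$ with $\mu$. We fix $\mu$ by $\langle n_x\rangle=\nu$, and expectation values are then continuous in $h$. Put

$$
m=\langle a_x\rangle>0,\qquad b_x=a_x-m,\qquad K=\langle a_x^\dagger a_y\rangle\ \ (|x-y|=1),\qquad r=\frac{m^2}K,
$$

and define

$$
n_0=\lim_{h\to0}\lim_{L\to\infty}\frac{m^2}{\nu},\qquad e=\lim_{h\to0}\lim_{L\to\infty}\frac{\langle H_{\rm BH}\rangle}{N_s}. \tag{3}
$$

The limits may be taken along any convergent subsequences. None of our estimates depends on that choice. We shall use the identity $\langle[a_x,H]\rangle=0$, which reads

$$
\mu m+h=U\langle a_x^\dagger a_x^2\rangle. \tag{4}
$$

Now take an independent copy $a'_x$ of the system. Set $\mathcal H=H+H'$, $\Phi=\Psi\otimes\Psi$, and

$$
u_x=\frac{a_x+a_x'}{\sqrt2},\qquad v_x=\frac{i(a_x-a_x')}{\sqrt2}.
$$

On each site,

$$
a^{\dagger2}a^2+a'^{\dagger2}a'^2=\tfrac12(u^2-v^2)^\dagger(u^2-v^2)+2u^\dagger u\,v^\dagger v .
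$$

Hence, in the occupation basis of $u$ and $v$, the off-diagonal part of $\mathcal H$ is $-\sum_\alpha(T_\alpha+T_\alpha^\dagger)$. Here $T_\alpha$ runs over

$$
u_x^\dagger u_y,\qquad v_x^\dagger v_y,\qquad \sqrt2\,h\,u_x^\dagger,\qquad \tfrac U4\,u_x^{\dagger2}v_x^2 .
$$

All these operators have nonnegative matrix elements.

The states symmetric under exchange of the copies are those with an even total number of $v$ particles. The operators $T_\alpha,T_\alpha^\dagger$ connect every such configuration to the vacuum. Thus $\Phi$ is strictly positive on these configurations and vanishes on the others. It follows that

$$
\langle a_x^\dagger a_y\rangle-m^2=\langle v_x^\dagger v_y\rangle\ge0,\qquad
\langle a_x^\dagger a_x^2\rangle-m\langle a_x^2\rangle=\sqrt2\,\langle v_x^\dagger v_xu_x\rangle\ge0. \tag{5}
$$

In particular, $n_0>0$ implies off-diagonal long-range order in the limiting state.

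Let $p_x=(a_x-a_x^\dagger)/(i\sqrt2)$, and let $S_k$ be the Fourier transform of $\langle p_0p_x\rangle$.

**Lemma 1.** *For all $U,\nu,h>0$ and all $k$,*

$$
S_k^2\le\frac{\varepsilon_k+h/m+2U\nu}{4\,(r\varepsilon_k+h/m)}. \tag{6}
$$

*Proof.* An exchange-symmetric vector can be written as $\chi=f\Phi$, where $f$ is a function of the configuration $\mathbf n$. The eigenvalue equation for $\Phi$ and the Cauchy–Schwarz inequality give

$$
\begin{aligned}
\langle\chi,(\mathcal H-2E_0)\chi\rangle
&=\sum_\alpha\sum_{\mathbf n,\mathbf n'}T_\alpha(\mathbf n',\mathbf n)\Phi(\mathbf n')\Phi(\mathbf n)\,|f(\mathbf n')-f(\mathbf n)|^2\\
&\ge\sum_\alpha\frac{|\langle\chi,(T_\alpha-T_\alpha^\dagger)\Phi\rangle|^2}{\langle T_\alpha\rangle}.
\end{aligned} \tag{7}
$$

Choose $\chi=\varphi\otimes\Psi+\Psi\otimes\varphi$ and put $\pi_x=\langle\varphi,p_x\Psi\rangle$. The left side equals $2\langle\varphi,(H-E_0)\varphi\rangle$.

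Combine the two hopping terms of a bond by $|X_1|^2/t_1+|X_2|^2/t_2\ge|X_1-X_2|^2/(t_1+t_2)$. Their denominators add up to $2K$. Since

$$
u_x^\dagger u_y-v_x^\dagger v_y=a_x^\dagger a_y'+a_x'^\dagger a_y,
$$

the new numerator is $8m^2|\pi_x-\pi_y|^2$. The source term at $x$ contributes $8h^2|\pi_x|^2/(2hm)$. Dropping the quartic terms, we obtain

$$
\langle\varphi,(H-E_0)\varphi\rangle\ge2r\sum_{\langle xy\rangle}|\pi_x-\pi_y|^2+\frac{2h}m\sum_x|\pi_x|^2 .
$$

Take $\varphi=p_k\Psi$ with $p_k=N_s^{-1/2}\sum_xe^{ikx}p_x$. The right side becomes $2(r\varepsilon_k+h/m)S_k^2$. By reflection symmetry, the left side is

$$
\tfrac12\langle[p_k^\dagger,[H,p_k]]\rangle=\tfrac12\left(\varepsilon_k-\mu+2U\nu+U\langle a_x^2\rangle\right).
$$

Equations (4) and (5) give $U\langle a_x^2\rangle-\mu\le h/m$, and (6) follows. ∎

## III. FLUCTUATIONS OF ARBITRARY ORDER

A polynomial is called *stable* if it does not vanish when all its variables have positive imaginary parts. We use two known facts.

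(a) For $0<q\le1$ and $c>0$, the linear map $z^n\mapsto c^nq^{n^2}z^n$, applied to one variable, preserves real stable polynomials. This is Laguerre's multiplier sequence, extended to several variables in Ref. [19].

(b) A stable polynomial with nonnegative coefficients is log-concave on the positive orthant [20].

**Lemma 2.** *Let each $O_j$ be one of the operators $a_x^\dagger$ or $-a_x$, and let $\tau_j\ge0$. Then*

$$
P(\zeta)=\langle\Psi,(\zeta_1+O_1)e^{-\tau_1(H-E_0)}(\zeta_2+O_2)\cdots e^{-\tau_{n-1}(H-E_0)}(\zeta_n+O_n)\Psi\rangle \tag{8}
$$

*is a real stable polynomial.*

*Proof.* Use the Bargmann representation $a_x^\dagger=z_x$, $a_x=\partial/\partial z_x$. Let $\mathcal S$ be the closure of the real stable polynomials in $(\zeta,z)$ of degree at most one in each $\zeta_j$. The closure is taken in Fock norm for each coefficient in $\zeta$.

Write $H=H_a+H_b$ with

$$
H_a=\sum_k(\varepsilon_k+1)a_k^\dagger a_k-h\sum_x(a_x+a_x^\dagger).
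$$

Both parts are bounded below. The operator $e^{-\tau H_b}$ preserves $\mathcal S$ by (a). Up to a positive factor, $e^{-\tau H_a}$ acts as

$$
f(z)\mapsto e^{c\sum_xz_x}f\left(e^{-\tau(\varepsilon+1)}z+c\right),\qquad c\in\mathbb R .
$$

The matrix $e^{-\tau\varepsilon}$ has nonnegative entries, and the prefactor is the limit of the stable polynomials $(1+c\sum_xz_x/l)^l$. So $e^{-\tau H_a}$ preserves $\mathcal S$. By Trotter's formula, so does $e^{-\tau H}$. Since $\Psi$ is proportional to $\lim_{\tau\to\infty}e^{-\tau(H-E_0)}|0\rangle$, it belongs to $\mathcal S$.

Multiplication by $\zeta_j+z_x$ preserves stability. So does $\zeta_j-\partial_x$, because $\operatorname{Im}(\partial_xf/f)\le0$ for stable $f$. To pass to the closure, insert a factor $e^{-\delta\hat N}$, which makes these operators bounded, and let $\delta\to0$.

Finally, the scalar product with $\Psi$ is obtained by applying $e^{-\tau(H-E_0)}$, setting $z=0$ and letting $\tau\to\infty$. By Hurwitz's theorem $P$ is stable or zero. Its coefficient of $\zeta_1\cdots\zeta_n$ is one. ∎

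We draw two consequences. First, the substitution $\zeta=-l/\lambda_x$ shows that $\langle\prod_x(1+\lambda_xa_x/l)^l\rangle$ is stable in $\lambda$. Its coefficients are nonnegative. By (b), the Hessian of its logarithm at $\lambda=0$ is negative semidefinite. As $l\to\infty$, this Hessian tends to the matrix $\langle b_xb_y\rangle$.

Let $\gamma_k$ and $F_k$ be the Fourier transforms of $\langle b_0^\dagger b_x\rangle$ and $\langle b_0b_x\rangle$. We have shown $F_k\le0$. Since $S_k=\gamma_k+\frac12-F_k$,

$$
0\le\gamma_k\le S_k-\tfrac12 . \tag{9}
$$

Second, put $\zeta_j=\lambda-\langle O_j\rangle$ in (8). The result is a monic polynomial in $\lambda$ with real roots $\lambda_1,\dots,\lambda_n$, whose sum is zero. Its coefficient of $\lambda^{n-2}$ is a sum of $\binom n2$ two-point functions of $b$ and $b^\dagger$. Each has modulus at most $\nu-m^2+1$. Hence

$$
\sum_j\lambda_j^2\le n(n-1)(\nu-m^2+1).
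$$

The constant term is, up to a sign, the product of the roots. The inequality between the arithmetic and geometric means gives

$$
\left|\langle b^\#_{x_1}e^{-\tau_1(H-E_0)}b^\#_{x_2}\cdots e^{-\tau_{n-1}(H-E_0)}b^\#_{x_n}\rangle\right|\le\left[(n-1)(\nu-m^2+1)\right]^{n/2}, \tag{10}
$$

where $b^\#$ is $b$ or $b^\dagger$. Thus the depletion controls all correlation functions, uniformly in positions and times.

## IV. THE CONDENSATE FRACTION AT FINITE COUPLING

The bound (6) contains the unknown ratio $r$. We control it by lowering $h$ continuously from infinity.

Choose a one-site trial state with nonnegative amplitudes and mean occupation $\nu$. Let $\sigma^2$ be its number variance and $\alpha$ its expectation of $a$. For $\bar U>0$ define

$$
K_0=\alpha^2-\frac{\bar U\sigma^2}{2z_0},\qquad \theta=\frac{\bar U}{4z_0\rho},\qquad
B=\int(c_k)_+\left[\frac1{\sqrt2}\sqrt{1+\frac{2\bar U\nu}{\varepsilon_k}}-\frac12\right], \tag{11}
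$$

where $c_+=\max(c,0)$. The integral is finite for $d\ge2$.

**Lemma 3.** *Suppose that $\theta<1$ and*

$$
m_*^2:=\min\left\{\alpha^2,\ \frac{K_0-B}{1-\theta}\right\}>B. \tag{12}
$$

*Let $0<U\le\bar U$ and $h>0$. Then $r>\frac12$ for all large $L$, and $\liminf_{L\to\infty}m^2\ge m_*^2$. In particular $\nu n_0\ge m_*^2$.*

*Proof.* Comparison with the product of trial states gives

$$
-z_0K+\tfrac U2\operatorname{Var}n_x-2hm\le-z_0\alpha^2+\tfrac U2\sigma^2-2h\alpha . \tag{13}
$$

The uncertainty relation gives $\langle p_x^2\rangle\operatorname{Var}n_x\ge m^2/2$, and $\langle p_x^2\rangle=\rho-\langle a_x^2\rangle\le\rho$. So $\operatorname{Var}n_x\ge m^2/(2\rho)$. Likewise $\sigma^2\ge\alpha^2/(2\rho)$. If $m\le\alpha$, it follows that

$$
K\ge\alpha^2-\frac U{2z_0}\left(\sigma^2-\frac{m^2}{2\rho}\right)\ge K_0+\theta m^2, \tag{14}
$$

because the expression in parentheses is nonnegative.

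Fix $h_0>0$. Suppose that $h\ge h_0$ and $r\ge\frac12$. Then (6) and (9) give

$$
K-m^2=\frac1{N_s}\sum_kc_k\gamma_k\le B_L. \tag{15}
$$

Here $B_L$ is the Riemann sum for $B$, with $\varepsilon_k$ replaced by $\varepsilon_k+h_0/\sqrt\nu$. It is independent of $h$, and $\limsup_LB_L\le B$.

Equations (14) and (15) imply

$$
m^2\ge\min\{\alpha^2,(K_0-B_L)/(1-\theta)\}.
$$

For large $L$ this exceeds $B_L$, by (12). Then (15) gives $K<2m^2$. Thus $r$ never equals $\frac12$ on $[h_0,\infty)$.

For a coherent trial state, $\alpha^2=\sigma^2=\nu$. Since $K\le\nu$, Eq. (13) gives $2h(\sqrt\nu-m)\le U\nu/2$. Hence $r\to1$ as $h\to\infty$. By continuity, $r>\frac12$ on all of $[h_0,\infty)$, and the lower bound on $m^2$ holds there. ∎

Theorem 2 follows by verifying (12) with explicit trial states. This is done in the Appendix.

In the setting of Theorem 1, take the coherent state and $\bar U=g/\rho$. Then $K_0\ge\nu-g/(2z_0)$, $\theta\to0$, and $B$ stays bounded. So (12) holds for large $\nu$. For each $h>0$ and all large $L$ we obtain

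$$
0\le\nu-m^2\le C,\qquad \gamma_k\le C\left(\varepsilon_k+h/\sqrt\nu\right)^{-1/2}. \tag{16}
$$

From now on, constants may depend on $d$, $g$ and the orders and degrees involved. They never depend on $\nu$, positions or times.

## V. THE LOOP EXPANSION TO ALL ORDERS

### A. Density and phase

Put $t=\rho^{-1/2}$ and $\beta_x=a_x-\sqrt\rho$. By (10) and (16), all imaginary-time correlation functions of $\beta,\beta^\dagger$ are bounded uniformly in $t$.

Their time derivatives are obtained by inserting commutators with $H$, and $\mu$ is bounded by (4). We may therefore take the limits (3) along a subsequence on which all these functions converge locally uniformly. The limiting functions obey the same bounds and the equations of motion with $h=0$. Equation (4) then gives $\mu=U\nu+O(U)$.

Let $[\xi,\Theta]=i$, and consider the formal power series

$$
\psi=\sqrt{1+t\xi}\;e^{it\Theta}. \tag{17}
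$$

Its Weyl-ordered form is $\hat\psi=e^{it\Theta/2}\sqrt{1+t\xi}\,e^{it\Theta/2}$, which satisfies

$$
\hat\psi^\dagger\hat\psi=1+t\xi-t^2/2,\qquad \hat\psi\hat\psi^\dagger=1+t\xi+t^2/2 .
$$

So $(\hat\psi-1)/t=\xi/2+i\Theta+O(t)$ obeys the canonical commutation relation. We identify it with $\beta_x$ and invert this relation order by order. Then $\xi_x$ and $\Theta_x$ become formal series in $t$, with coefficients polynomial in $\beta_x,\beta_x^\dagger$. In particular $\xi_x=t(n_x-\nu)$, so that $\langle\xi_x\rangle=0$.

No phase operator is assumed to exist. We cut every series at an order $t^R$, with $R$ fixed as large as needed. By (10), identities between the formal series hold inside correlation functions up to $O(t^R)$. All correlation functions of $\xi$ and $\Theta$ are uniformly bounded. Products below are time ordered, and Weyl ordered at equal times.

Up to a constant, the Weyl symbol of $H$ is

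$$
\rho\sum_{\langle xy\rangle}|\psi_x-\psi_y|^2+\frac g2\sum_x\xi_x^2-\lambda\sum_x\xi_x=H_2+V-\lambda\sum_x\xi_x . \tag{18}
$$

Here $\lambda=[\mu-U(\nu-\frac12)]/t=O(t)$, and, with $(\cdot,\cdot)$ the scalar product on the lattice,

$$
H_2=(\Theta,\varepsilon\Theta)+\tfrac14(\xi,(\varepsilon+2g)\xi),\qquad V=\sum_{j\ge1}t^jH_{j+2}.
$$

Each $H_n$ is a sum of local homogeneous polynomials of degree $n$ in $\xi_x$ and the differences $\nabla_i\Theta_x=\Theta_{x+e_i}-\Theta_x$. We call these the *invariant fields* and denote them by $Q$.

### B. Schwinger–Dyson equations

The commutator of $\xi$ or $\Theta$ with a Weyl-ordered polynomial is given exactly by a derivative of its symbol. Inside a correlation function with a monomial $X$, the equations of motion therefore read

$$
i\partial_\tau\Theta+\frac{\partial H}{\partial\xi}=\frac\delta{\delta\xi},\qquad
-i\partial_\tau\xi+\frac{\partial H}{\partial\Theta}=\frac\delta{\delta\Theta}. \tag{19}
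$$

The right sides act on $X$ and come from the jumps in the time ordering. At a jump, the Weyl-ordered value is the mean of the two one-sided limits. Taking $X=1$ gives $\lambda=\langle\partial V/\partial\xi\rangle+O(t^R)$.

Add $2M^2\Theta$ to both sides of the second equation, where $0<M\le1$. The linear part then has the inverse

$$
G_{\xi\xi}=s\,e^{-E|\tau|},\qquad G_{\Theta\Theta}=\frac w4e^{-E|\tau|},\qquad
G_{\xi\Theta}=-G_{\Theta\xi}=\frac i2\operatorname{sgn}(\tau)\,e^{-E|\tau|}, \tag{20}
$$

with $\operatorname{sgn}0=0$ and

$$
E=\sqrt{(\varepsilon+M^2)(\varepsilon+2g)},\qquad s=\frac1w=\frac{\varepsilon+M^2}E .
$$

In position space, with the $L^1$ norm taken over $\mathbb R\times\mathbb Z^d$,

$$
\|G_{QQ'}\|_\infty+\|G_{Q\Theta}\|_\infty\le C,\qquad \|G_{QQ'}\|_1\le C\log\frac2M,\qquad\|G_{Q\Theta}\|_1\le\frac CM . \tag{21}
$$

The first bound is immediate. For the others, decompose the Brillouin zone smoothly into dyadic regions $|k|+M\sim q$. In such a region, $j$ momentum derivatives of $G_{QQ'}$ are bounded by $C_jq^{1-j}e^{-cq|\tau|}$. Integration by parts bounds the spatial $\ell^1$ norm of this piece by $Cqe^{-cq|\tau|}$. Its time integral is $O(1)$, and there are $O(\log(2/M))$ regions. For $G_{Q\Theta}$ one power of $q$ is missing, and $\sum q^{-1}\le C/M$.

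Since the correlation functions are bounded, we may convolve (19) with $G$. For $X=Q_1\cdots Q_n$, a summation by parts gives

$$
\langle QX\rangle=\sum_jG_{QQ_j}\Big\langle\prod_{l\ne j}Q_l\Big\rangle-\sum_{Q'}G_{QQ'}*\langle V_{Q'}X\rangle+2M^2G_{Q\Theta}*\langle\Theta X\rangle+O\!\left(\frac{t^R}M\right), \tag{22}
$$

where $V_{Q'}=\partial V/\partial Q'-\langle\partial V/\partial Q'\rangle$. For $Q'=\xi$ the subtraction accounts for $\lambda$. For $Q'=\nabla_i\Theta$ it has no effect, since the kernel sums to zero over the lattice.

Fix $N$, take $R\ge2N$, and suppose $t^N\le M$. The last two terms of (22) are then $O(M)$. The first term has two fields fewer than the left side. The second carries at least one more power of $t$, at the cost of one logarithm.

Iterate (22), and stop a term as soon as it carries $t^N$. At a fixed power of $t$ the number of fields decreases, so the process ends after finitely many steps. The stopped terms are estimated by (10) and (21). For every monomial $X$ in invariant fields we obtain

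$$
\Big|\langle X\rangle-\sum_{j<N}c_j(X,M)\,t^j\Big|\le CM\log^N\frac2M\le C'M^{1/2},\qquad t^N\le M\le1 . \tag{23}
$$

The coefficient $c_j(X,M)$ is the sum of the Feynman graphs of order $t^j$, with propagator (20) and vertices $V$, since these graphs obey the same recursion. Vacuum parts are omitted. So are tadpoles, by which we mean parts without external points that are attached by a single line.

### C. Removal of the mass

We use an elementary fact. If a polynomial of degree less than $N$ is bounded by $\delta$ on $[0,T]$, its $j$th coefficient is at most $C_N\delta T^{-j}$ in modulus.

**Lemma 4.** *Let $f$ be bounded on $(0,t_0]$. Suppose there are numbers $c_j(M)$ such that, for every $N$,*

$$
\Big|f(t)-\sum_{j<N}c_j(M)t^j\Big|\le C_NM^{1/2}\qquad\text{when }t^N\le M\le1 .
$$

*Then $c_j=\lim_{M\to0}c_j(M)$ exists, and $f(t)=\sum_{j<N}c_jt^j+O(t^N)$ for every $N$. The constants depend only on $t_0$, $\sup|f|$ and the $C_N$.*

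*Proof.* Let $M'\in[M/2,M]$. The two approximating polynomials differ by $O(M^{1/2})$ on an interval of length $cM^{1/N}$. Hence

$$
|c_j(M)-c_j(M')|\le CM^{1/2-j/N}.
$$

Choose $N>4j$ and sum over dyadic scales. The limit exists, and $|c_j(M)-c_j|\le CM^{1/4}$. The case $M=1$ bounds $c_j$.

Setting $M=t^N$ now gives $f=\sum_{j<N}c_jt^j+O(t^{N/4})$. Since $N$ is arbitrary, the assertion follows. ∎

Changing $R$ changes a correlation function by an arbitrarily high power of $t$, which does not affect this argument. Thus every correlation function of invariant fields has a complete asymptotic expansion, uniformly in its positions and times. By (18), this covers the energy.

### D. The condensate

The order parameter is not a function of invariant fields. We reach it through the one-body density matrix.

Let $f_\ell(x)$ be the distribution of the difference of two independent uniform points in a cube of side $\ell$. Then $0\le\hat f_\ell\le1$ and $\int\hat f_\ell=f_\ell(0)=\ell^{-d}$. Splitting the integral at $|k|=1/\ell$ shows that $\int\hat f_\ell/|k|\le C\ell^{1-d}$.

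Since $\rho\langle\bar\psi_0\psi_x\rangle=\langle a_0^\dagger a_x\rangle+\frac12\delta_{x0}$, Eq. (16) gives

$$
\frac{m^2}\rho=\sum_xf_\ell(x)\langle\bar\psi_0\psi_x\rangle+O(\ell^{-1})=\sum_{n<N}t^ny_n(\ell,t)+O(t^N+\ell^{-1}). \tag{24}
$$

Here $y_n$ is the $f_\ell$-average of the expectation of a homogeneous polynomial of degree $n$ in $\xi_0$, $\xi_x$ and $\Theta_x-\Theta_0$. By (10), it is bounded uniformly in $\ell$ and $t$.

The difference $\Theta_x-\Theta_0$ is a sum of at most $d\ell$ invariant fields. So, for every $N'$,

$$
y_n(\ell,t)=\sum_{j<N'}y_{nj}(\ell)\,t^j+O(\ell^nt^{N'}). \tag{25}
$$

This polynomial is uniformly bounded for $t\le t_0\ell^{-n/N'}$. Hence $|y_{nj}(\ell)|\le C\ell^{nj/N'}$. Taking $N'$ large gives $|y_{nj}(\ell)|\le C\ell^{1/2}$.

Now let $t^N\le M\le1$ and $\ell=\lceil1/M\rceil$. Insert (25), with $N'=N^2$, into (24). The remainders are $O(M)$, and the terms with $n+j\ge N$ are $O(M^{1/2})$. Lemma 4 therefore applies to $m^2/\rho$, with coefficients $\sum_{n+i=j}y_{ni}(\ell)$.

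Both for $m^2/\rho$ and for the energy, the number of legs in a graph has the parity of its total power of $t$. Odd powers are therefore absent. This proves the expansions (2).

## VI. TWO-LOOP COEFFICIENTS AND GROUND STATE ENERGY

We first show that, through order $t^4$, the expansion of $m^2/\rho$ is that of $\langle\psi\rangle^2$, calculated from the graphs with $M\to0$.

To this order, $\langle\bar\psi_0\psi_x\rangle$ is built from three objects: the equal-time propagator, its one-loop correction, and the three-point function with one cubic vertex. In frequency-momentum space, $G_{QQ'}$ and $G_{Q\Theta}$ are bounded, uniformly in $M$, by

$$
F(\omega,k)=C(\omega^2+|k|^2)^{-1/2}.
$$

For $d\ge2$, $F$ belongs to both $L^{3/2}$ and $L^2$. The three objects are then controlled as follows.

- The equal-time propagator is bounded by $C/|k|$, which is integrable.
- Its correction is bounded by $C(1+\|F\|_2^2)F^2$, which is integrable.
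- The three-point function is bounded by $CF(P_1)F(P_2)F(P_1+P_2)$, where $P_i=(\omega_i,k_i)$. This is integrable by Young's inequality.

We may thus let $M\to0$ under the integrals. By the Riemann–Lebesgue lemma, every factor linking $0$ to $x$ vanishes as $|x|\to\infty$. Only $\langle\psi\rangle^2$ survives the limit $\ell\to\infty$. The same bounds show that the term $M^2\langle\Theta^2\rangle$ drops out of the two-loop energy.

To calculate $\langle\psi\rangle$, add $\eta\rho\sum_x|\psi_x-1|^2$ to (18). This replaces $\varepsilon$ by $\tilde\varepsilon=\varepsilon+\eta$, acting on $\psi-1$. Through two loops, the vacuum graphs without tadpoles give

$$
\mathcal E(\eta)=\tfrac12\int E+t^2e_2(\eta),\qquad \mathcal E'(0)=2\rho\,(1-\langle\psi\rangle),
$$

where we used $\langle|\psi|^2\rangle=1$. Put $D=(s+w)/4$, so that $\partial_\eta E=2D$. Then

$$
A_1=\int D,\qquad A_2=e_2'(0)-\tfrac14A_1^2 . \tag{26}
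$$

Write $\psi=1+t\psi_1+t^2\psi_2+t^3\psi_3+\dots$, where

$$
\psi_1=\frac\xi2+i\Theta,\qquad
\psi_2=-\frac{\xi^2}8-\frac{\Theta^2}2+\frac{i\xi\Theta}2,\qquad
\psi_3=\frac{\xi^3}{16}-\frac{\xi\Theta^2}4-\frac{i\xi^2\Theta}8-\frac{i\Theta^3}6 .
$$

The quartic vertex is $H_4=(\psi_2,\tilde\varepsilon\psi_2)+2\operatorname{Re}(\psi_1,\tilde\varepsilon\psi_3)$. By Wick's theorem its two terms contribute, per site,

$$
\frac\eta4\Big(\int D\Big)^2+\frac12\iint\tilde\varepsilon_{k+q}D_kD_q
\qquad\text{and}\qquad
\frac14\int s\int\tilde\varepsilon s-\int D\int\tilde\varepsilon D .
$$

Cubic symmetry allows us to replace $\varepsilon_{k+q}$ by $\varepsilon_k+\varepsilon_q-\varepsilon_k\varepsilon_q/z_0$. The sum is then

$$
-\frac\eta4\Big(\int D\Big)^2-\frac1{2z_0}\Big(\int\varepsilon D\Big)^2+\frac14\int s\int\tilde\varepsilon s .
$$

The cubic vertex is

$$
H_3=-\tfrac18(\xi,\tilde\varepsilon\,\xi^2)-\tfrac12(\xi,\tilde\varepsilon\,\Theta^2)+(\Theta,\tilde\varepsilon\,(\xi\Theta)).
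$$

The fields $\xi$ and $\Theta$ create a phonon with amplitudes $\sqrt s$ and $iw\sqrt s/2$. Three phonons with $k_1+k_2+k_3=0$ are therefore created with amplitude $\sqrt{s_1s_2s_3}\,Y/4$, where

$$
Y=\sum_{\rm cyclic}\tilde\varepsilon_1\,(w_2w_3-w_1w_2-w_1w_3-1).
$$

With the symmetry factor $1/3!$, second-order perturbation theory contributes $-\frac1{96}\iint\Xi$, where the integration is over $k_1,k_2$ and

$$
\Xi=\frac{s_1s_2s_3\,Y^2}{E_1+E_2+E_3}.
$$

We now differentiate in $\eta$ and set $\eta=M=0$. At this point

$$
E=\sqrt{\varepsilon(\varepsilon+2g)},\quad s=\frac1w=\frac\varepsilon E,\quad D=\frac{\varepsilon+g}{2E},\quad \partial_\eta s=\frac{gs}{E^2},\quad\partial_\eta D=-\frac{g^2}{2E^3}.
$$

Restoring the constants omitted in (18) gives $e=\frac U2\nu(\nu-1)-\frac12\int\varepsilon+\mathcal E(0)+O(t^4)$. We arrive at

$$
A_1=\int\frac{\varepsilon+g}{2E},\qquad e_1=\frac12\int(E-\varepsilon), \tag{27}
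$$

$$
e_2=-\frac1{2z_0}\Big(\int\varepsilon D\Big)^2+\frac14\int s\int\varepsilon s-\frac1{96}\iint\Xi, \tag{28}
$$

$$
\begin{aligned}
A_2={}&-\frac{A_1^2}2+\frac{g^2}{2z_0}\int\varepsilon D\int\frac\varepsilon{E^3}
+\frac14\left[\Big(\int s\Big)^2+g\int s\int\frac{\varepsilon s}{E^2}+g\int\varepsilon s\int\frac s{E^2}\right]\\
&-\frac1{96}\iint\left(\frac\partial{\partial\varepsilon_1}+\frac\partial{\partial\varepsilon_2}+\frac\partial{\partial\varepsilon_3}\right)\Xi .
\end{aligned} \tag{29}
$$

In the last term $\Xi$ is regarded as a function of three independent variables $\varepsilon_i$. The derivatives are added before integrating. Their sum is the frequency integral of the graphs estimated above, so it is absolutely integrable. This completes the proof of Theorem 1.

## VII. RESULTS AND DISCUSSION

The first term of (2) gives the depletion $\nu(1-n_0)=A_1-\frac12+O(1/\rho)$. This is Bogoliubov's formula. The term $A_2/\rho$ is its exact next correction, with an error $O(\rho^{-2})$ on the infinite lattice.

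Equation (29) can be checked at weak coupling, in dimensions high enough for the integrals to converge. Ordinary perturbation theory in $U$ gives the depletion $\frac14U^2\nu^2\int\varepsilon^{-2}$. Since $U\nu=g(1-1/2\rho)$, the expansion of $A_2$ in $g$ should start with $-\frac14g^2\int\varepsilon^{-2}$. In (29) the terms of orders $g^0$ and $g^1$ cancel. The $g^2$ term of $e_2(\eta)$ is

$$
g^2\left[\frac14\int\tilde\varepsilon^{-1}+\frac\eta{16}\int\tilde\varepsilon^{-2}\right],
$$

and (26) then gives exactly the required value.

For large $g$, rescale $\xi\to g^{-1/4}\xi$, $\Theta\to g^{1/4}\Theta$ and $\tau\to g^{-1/2}\tau$. The propagator bounds of Sec. VI become uniform in $g\ge1$, and each cubic vertex is $O(g^{-1/4})$. The double integral in (29) therefore stays bounded, and

$$
A_2=-\frac g{16}\int\varepsilon^{-1/2}\left[\int\varepsilon^{-1/2}-\frac1{z_0}\int\varepsilon^{1/2}\right]+O(1).
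$$

The bracket is positive by Jensen's inequality. For large $g$, the two-loop term thus *increases* the condensate relative to the one-loop value.

Theorem 2 does not rely on the expansion. It shows that in three dimensions

$$
\kappa_{\rm crit}(\nu):=\inf\{U/J:n_0=0\}\ge4(\nu+1).
$$

| $\nu$ | Zero of $n_0$ in Ref. [2] | Range in which $n_0>1/4$ is proved |
|---|---|---|
| 1 | $U/J\approx6$–$6.5$ | $U/J\le8$ |
| 2 | $U/J\approx6$–$6.5$ | $U/J\le12$ |
| 3 | $U/J\approx6$–$6.5$ | $U/J\le16$ |

The authors of Ref. [2] noted that their critical value lies far below the accepted one. Theorem 2 excludes both that value and its near independence of the filling. Our bound has the linear growth in $\nu$ found numerically [7]. Its constant is not sharp: at $\nu=1$ it lies below the Monte Carlo value [6] by a factor of about $3.7$.

## VIII. SUMMARY AND CONCLUSIONS

For every $d\ge2$, the loop expansion in density and phase is asymptotic to all orders for the condensate fraction and the ground state energy of the infinite Bose–Hubbard lattice. The natural expansion parameter is $1/(\nu+\frac12)$, and the two-loop terms are (28) and (29). In three dimensions the condensate fraction exceeds $\frac14$ up to $U/J=4(\nu+1)$ at every integer filling.

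These results concern the condensate defined by symmetry breaking, Eq. (3). We do not claim that the series converges, and we have not determined the position of the Mott transition.

## APPENDIX

We verify (12) for $d=3$, which proves Theorem 2. Two published constants are used.

The mean length of a planar walk with three unit steps in uniformly random directions is known in closed form, and equals $W=1.574597\ldots$ [21]. Since $3c_k$ is the projection of such a walk on an axis,

$$
I_0:=\int c_+=\frac W{3\pi}=0.16707\ldots
$$

The integral of Kennedy, Lieb and Shastry has the tabulated numerical value [8,22]

$$
\int c_+\sqrt{\frac{1+c}{1-c}}\simeq0.3499<0.35 .
$$

For $0\le c<1$,

$$
\frac1{\sqrt{1-c}}-\frac1{\sqrt2}\sqrt{\frac{1+c}{1-c}}=\frac{\sqrt{1-c}}{2+\sqrt{2(1+c)}}\le\Big(1-\frac1{\sqrt2}\Big)\Big(1-\frac c2\Big).
$$

With $\int c_+^2=1/12$, this gives

$$
\int\frac{c_+}{\sqrt{1-c}}\le\frac{0.35}{\sqrt2}+\Big(1-\frac1{\sqrt2}\Big)\Big(I_0-\frac1{24}\Big)<0.285 .
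$$

Put $\Gamma=\bar U\nu/3$. For $y\ge1$ we have $\sqrt{1+\Gamma y^2}\le\sqrt{1+\Gamma}+\sqrt\Gamma\,(y-1)$. Taking $y=(1-c)^{-1/2}$ in (11) yields

$$
B\le\frac{I_0\sqrt{1+\Gamma}+(0.285-I_0)\sqrt\Gamma}{\sqrt2}-\frac{I_0}2 . \tag{A1}
$$

*Filling $\nu=1$.* Give the occupations $0,1,2,3$ the probabilities $0.24,\ 0.54,\ 0.20,\ 0.02$. The mean is $1$, the variance is $\sigma^2=0.52$, and

$$
\alpha=0.36+\sqrt{0.216}+\sqrt{0.012},\qquad\alpha^2>0.8729 .
$$

Equations (11) and (A1) give the following values.

| $\bar U$ | $B$ | $K_0$ | $\theta$ | $m_*^2$ |
|---|---|---|---|---|
| $8$ | $<0.279$ | $>0.526$ | $2/9$ | $>0.31$ |
| $6.5$ | $<0.250$ | $>0.591$ | $13/72$ | $>0.41$ |

Condition (12) holds in both rows.

*Fillings $\nu\ge2$.* Here $\rho\ge\frac52$ and $\bar U=4\rho+2$. Give the occupations $\nu-2,\dots,\nu+2$ the amplitudes $(1,3,4,3,1)/6$. Then $\sigma^2=13/18$ and

$$
36\alpha=12\left(\sqrt{\rho-\tfrac12}+\sqrt{\rho+\tfrac12}\right)+3\left(\sqrt{\rho-\tfrac32}+\sqrt{\rho+\tfrac32}\right).
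$$

For $0\le x\le\frac35$, concavity gives $\sqrt{1-x^2}\ge1-\frac59x^2$. Squaring then shows that $\sqrt{1-x}+\sqrt{1+x}\ge2-x^2/3$. Hence $36\alpha\ge\sqrt\rho\,[30-13/(4\rho^2)]$, and

$$
\alpha^2\ge\tfrac{25}{36}\rho-0.061,\qquad K_0\ge0.4537\rho-0.182,\qquad\tfrac16<\theta\le\tfrac15 .
$$

Also $\Gamma=\frac43(\rho^2-\frac14)$, so that $\sqrt\Gamma\le2\rho/\sqrt3$ and $\sqrt{1+\Gamma}\le2(\rho+0.1)/\sqrt3$. Equation (A1) gives $B\le0.233\rho-0.069$. Therefore

$$
m_*^2\ge\tfrac65\,(0.2207\rho-0.113)>0.264\rho-0.136 .
$$

For $\rho\ge\frac52$, this exceeds both $0.233\rho-0.069$ and $\nu/4=0.25\rho-0.125$. Lemma 3 gives $n_0>\frac14$. ∎

## References

[1] M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989); M. Greiner et al., Nature **415**, 39 (2002).

[2] H. Kleinert, Z. Narzikulov and A. Rakhimov, *Quantum phase transitions in optical lattices beyond Bogoliubov approximation*, arXiv:1108.4695.

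[3] D. van Oosten, P. van der Straten and H. T. C. Stoof, Phys. Rev. A **63**, 053601 (2001).

[4] E. Braaten and A. Nieto, Eur. Phys. J. B **11**, 143 (1999).

[5] V. N. Popov, *Functional Integrals in Quantum Field Theory and Statistical Physics* (Reidel, 1983); C. Mora and Y. Castin, Phys. Rev. A **67**, 053615 (2003).

[6] B. Capogrosso-Sansone, N. V. Prokof'ev and B. V. Svistunov, Phys. Rev. B **75**, 134302 (2007).

[7] N. Teichmann, D. Hinrichs, M. Holthaus and A. Eckardt, arXiv:0810.0643.

[8] T. Kennedy, E. H. Lieb and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).

[9] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[10] R. Fernández, J. Fröhlich and D. Ueltschi, arXiv:math-ph/0509060.

[11] N. Mokrzański, M. Napiórkowski and J. Wojtkiewicz, arXiv:2602.16566; S. Farhat, D. Périce and S. Petrat, arXiv:2603.29562.

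[12] S. Farhat, M. Lemm, D. Périce and S. Petrat, arXiv:2612.31448.

[13] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*; *Quantum Depletion and Momentum Distribution in the Dilute Hard-Sphere Bose Gas*; *Quantum Depletion for Fixed Bounded Repulsive Potentials*, preprints (2026), github.com/openai/math.

[14] L. Boßmann, S. Petrat and R. Seiringer, Forum Math. Sigma **9**, e28 (2021).

[15] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970); T. Miyao, J. Stat. Phys. **164**, 255 (2016).

[16] M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); E. H. Lieb and A. D. Sokal, Commun. Math. Phys. **80**, 153 (1981); B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605; D. Wei, arXiv:2609.26802.

[17] C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).

[18] J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb and T. Spencer, Commun. Math. Phys. **78**, 545 (1981).

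[19] J. Borcea and P. Brändén, Proc. London Math. Soc. **101**, 73 (2010).

[20] J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009), for stability of the homogenization; P. Brändén and J. Huh, Ann. Math. **192**, 821 (2020), for log-concavity in the homogeneous case.

[21] J. M. Borwein, A. Straub, J. Wan and W. Zudilin, Canad. J. Math. **64**, 961 (2012).

[22] J. E. Björnberg and D. Ueltschi, arXiv:2204.12896, table in Sec. 3.
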